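\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Phase}{\textsc{Phase}}
\newcommand{\Pair}{\textsc{Pair}}

\title{Mader's $\mathcal{S}$-Path Packing in $O(m\sqrt{n}\,\alpha(n))$ Deterministic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be an undirected graph with $n$ vertices and $m$ edges, in which $k$ terminals are divided into blocks. Mader's $\cS$-path packing problem asks for as many vertex-disjoint paths as possible, each joining terminals of two different blocks. It contains both non-bipartite matching and Menger's disjoint paths problem.

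We give a deterministic algorithm that runs in $O(m\min\{k,\sqrt n\}\,\alpha(n))$ time, where $\alpha$ is the inverse Ackermann function. This improves the $O(mnk)$ bound of Iwata and Kinoshita, and is within the factor $\alpha(n)$ of the Micali--Vazirani bound for the special case of matching. The algorithm uses no linear algebra. With a logarithmic factor in place of $\alpha(n)$, it also packs non-zero $A$-paths over arbitrary groups and, more generally, non-returning $A$-paths.
\end{abstract}

\section{Introduction}

Consider an undirected graph $G=(V,E)$ with $n$ vertices, $m$ edges and no isolated vertex, a set $T\subseteq V$ of $k$ \emph{terminals}, and a partition $\cS$ of $T$ into \emph{blocks}. An $\cS$-path joins terminals of two different blocks and has no terminal in its interior. Mader's $\cS$-path packing problem asks for a largest family of vertex-disjoint $\cS$-paths. We write $\nu$ for the size of such a family, so $\nu\le k/2$.

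Two blocks give Menger's problem, and the partition of $V$ into singletons gives maximum matching. Gallai~\cite{gallai} reduced the case of singleton blocks to matching. Mader~\cite{mader} proved a min-max theorem for the general case, and Lov\'asz~\cite{lovasz} obtained a polynomial algorithm through matroid matching. The fastest algorithms so far use Schrijver's linear representation of this reduction~\cite{schrijver}. The best deterministic bound is $O(mnk)$, due to Iwata and Kinoshita~\cite{ik}, who sped up the Gabow--Stallmann algorithm~\cite{gs} on these instances. Matching, in contrast, has been solvable in $O(m\sqrt n)$ time since the work of Micali and Vazirani~\cite{mv,vazirani}. We close this gap up to an inverse Ackermann factor.

\begin{theorem}\label{thm:main}
Mader's $\cS$-path packing problem can be solved deterministically in
\[
O\bigl(m\cdot\min\{\nu+1,\sqrt n\}\cdot\alpha(n)\bigr)
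\]
time.
\end{theorem}

We work on a word RAM and use one uninitialized table of $O(n|\cS|)$ words. A balanced search tree in its place gives $O(m)$ space, with $\log n$ instead of $\alpha(n)$ in the running time.

The method extends to the model of Pap~\cite{pap07}. There, each terminal has a colour from a set $\Omega$, and each edge $uv$ carries mutually inverse permutations $\sigma_{uv},\sigma_{vu}$ of $\Omega$. Parallel edges are allowed. A path between two terminals, with no terminal inside, is \emph{non-returning} if transporting the colour of one end along it does not give the colour of the other end. Identity permutations give $\cS$-paths. A group acting on itself, with all terminals coloured by the identity element, gives the non-zero $A$-paths of~\cite{cggggls}.

\begin{theorem}\label{thm:group}
Suppose that the permutations can be evaluated, and colours compared in some linear order, in constant time. Then a largest family of vertex-disjoint non-returning paths can be found deterministically in $O(m\min\{\nu+1,\sqrt n\}\log m)$ time, where $\nu$ is its size.
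\end{theorem}

Our algorithm works in phases. A phase runs Edmonds' weighted search on a matching instance that is built during the search. This instance is a relaxation of the packing problem, and its blossoms force the solutions that we extract to be genuine packings. One phase need not block all cheapest augmentations. We therefore raise the costs around the vertices it has changed, and show that it leaves at most three times as many cheapest augmentations as it has made. This weaker property is enough for $O(\sqrt n)$ phases.

A deterministic bound of $O(mn^{1/2-\varepsilon})$ would improve on the known bounds for matching itself. We do not know whether the factor $\alpha(n)$ can be removed, and we do not reach the recent randomized bounds for matching mentioned below.

\subsection{Related work}

\paragraph{Linear matroid parity}
Cheung, Lau, and Leung~\cite{cll} solve Mader's problem in randomized $O(n^\omega)$ time, where $\omega$ is the matrix multiplication exponent. Theorem~\ref{thm:main} is faster when $m\,\alpha(n)=o(n^{\omega-1/2})$. Hamada and Iwata~\cite{hi} recently gave a shortest augmenting path algorithm for linear matroid parity. It finds one path per search and yields $O(mn^2)$ for Mader's problem. Terao~\cite{terao} obtained a faster randomized algorithm for graphic matroid parity.

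\paragraph{Combinatorial algorithms}
Chudnovsky, Cunningham, and Geelen~\cite{ccg} pack non-zero $A$-paths in $O(n^5)$ time, and Pap~\cite{pap08} packs non-returning paths in polynomial time. Yamaguchi~\cite{yamaguchi} determined when group-labelled problems of this kind admit a Schrijver-type reduction to linear matroid parity. Linear time per augmentation is known for edge-disjoint $T$-paths~\cite{iy} and for half-integral packings~\cite{iyy}.

\paragraph{Matching}
For general graphs, Li, Li, and Zhang~\cite{llz} give a randomized $n^{2+o(1)}$-time algorithm, and a recent preprint~\cite{openai} claims randomized $m^{1+o(1)}$ time.

\paragraph{Sources of our techniques}
Doubling the non-terminals goes back to Gallai~\cite{gallai}. Relaxing the problem to matching by colouring vertices is close in spirit to Pap's min-max formula~\cite{pap07}. The outline of a phase follows Gabow's weighted approach~\cite{gabow} to the method of Hopcroft and Karp~\cite{hk}. Lemma~\ref{lem:pair} is the double depth-first search of Micali and Vazirani~\cite{mv}, which we reprove because we need an additional property. Charging more for recently used elements is familiar from multiplicative-weights methods.

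\section{Reduction to weighted matching}\label{sec:reduce}

We call the block of a terminal $t$ its \emph{colour} $\theta(t)$. Attach a new pendant vertex to each terminal and pass the role of terminal to it. A path between new terminals of different colours contains an $\cS$-path of the original instance, so $\nu$ is unchanged. We may thus assume that every terminal is a leaf adjacent to a non-terminal. A \emph{packing} is a family of vertex-disjoint $\cS$-paths.

Fix a packing $P$ and a cost function $w\colon E\to\mathbb{Z}_{\ge0}$ that vanishes exactly on the edge set $E(P)$. Write $w(Q)$ for the total cost of the edges of a packing $Q$, and put
\[
\lambda(P,w)=\min\left\{\frac{w(Q)}{|Q|-|P|}\;\middle|\; Q\text{ is a packing with }|Q|>|P|\right\},
\]
which is $\infty$ if $P$ is maximum. Whenever we discuss a vertex or an edge of $P$, the letters $a$ and $b$ denote the colours of the ends of its path, drawn with $a$ on the left. Every statement about $a$ has a mirror image about $b$, which we usually omit.

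We now define an auxiliary graph $K$, whose vertices we call \emph{nodes}. Each terminal is a node. Each non-terminal $v$ is replaced by a \emph{gadget} with two adjacent \emph{hubs} $v^1,v^2$ and some \emph{ports}. The port of colour $x$ consists of nodes $p_v^x,q_v^x$, the \emph{port edge} $p_v^xq_v^x$, and the edges $q_v^xv^1$ and $q_v^xv^2$. All these edges are \emph{internal} and have cost zero. A port is created only when it is first needed.

An edge $e\in E$ is represented by edges of cost $w(e)$, called its \emph{links}. During the search, an edge between non-terminals may become \emph{owned} by one of its ends $u$, which then has a colour $c(u)$. The links are as follows, with $i\in\{1,2\}$.
\begin{itemize}
\item An edge $tv$ at a terminal $t$ has the \emph{terminal link} $tp_v^{\theta(t)}$. We regard $t$ as its owner.
\item An edge $uv$ owned by $u$, with $x=c(u)$, has the \emph{direct links} $u^ip_v^x$ and the \emph{reverse links} $p_u^xv^i$. These links have colour $x$.
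\item An unowned edge $uv$ of $P$, with $u$ on the left, has the \emph{plain link} $p_u^bp_v^a$.
\end{itemize}
For the analysis we also use a graph $\widehat K$. It is $K$ together with the \emph{virtual links} $p_u^ap_v^b$ for each unowned edge $uv$ of $P$ as above, and $u^iv^j$ for each other unowned edge $uv$. Both graphs have size $O(m)$.

A matching is \emph{complete} if it covers all nodes of all gadgets. It then has either no link or two links at each gadget. It \emph{uses} a port if it does not contain the port edge. Initially no edge between non-terminals is owned, and $P$ is represented by a complete matching $M$ of cost zero. It consists of the links of $E(P)$, the edges $v^1q_v^a$ and $v^2q_v^b$ for $v$ on $P$, the edge $v^1v^2$ for every other $v$, and the port edges of all remaining ports.

The graph $\widehat K$ is a relaxation of the problem, whatever the owners and their colours are.

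\begin{lemma}\label{lem:route}
For every packing $Q$, the graph $\widehat K$ has a complete matching $N$ whose links are one link of each edge of $Q$, and which has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $N$ contains a reverse link $p_u^xv^i$, then it uses the port of colour $x$ at $v$.
\item For $v$ on $P$, it contains neither $q_v^av^2$ nor $q_v^bv^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
To obtain a complete matching, it suffices to choose links so that the two links at a vertex do not share a $p$-node. Each of them then takes one hub, directly or through its port. Follow a path of $Q$ from a terminal of colour $s$. We claim that, for each non-terminal $v$ on it and each colour $y\ne s$, the links up to $v$ can be chosen so that the last one does not end at $p_v^y$. This holds at the first non-terminal. Consider the next edge $vv'$ and a colour $y\neq s$.

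If the edge is owned and has colour $x$, it has a link from a hub of $v$ to $p_{v'}^x$ and a link from $p_v^x$ to a hub of $v'$. Take the first if $y\ne x$ and the second if $y=x$. If it is an unowned edge of $P$, it has the links $p_v^ap_{v'}^b$ and $p_v^bp_{v'}^a$. Take the one starting at $p_v^y$ if $y\in\{a,b\}$, and otherwise one that does not start at $p_v^s$. Any other edge has a link between hubs. In no case does the chosen link start at $p_v^s$, so the claim at $v$ lets us avoid a conflict. At the last non-terminal, take $y$ to be the colour of the last terminal.

A reverse link violating (a) can be replaced by a direct link, which lowers the number of reverse links. Finally, (b) is achieved by exchanging the two hubs of $v$ if necessary.
\end{proof}

\section{Revisiting Edmonds' search}\label{sec:search}

We recall the search of Edmonds' weighted matching algorithm~\cite{edmonds}, started from zero dual variables as in~\cite{gabow}. It maintains a laminar family of blossoms $B$ with values $z_B\ge0$, and potentials $\pi$ on the nodes. A \emph{top node} is a maximal blossom or a node in no blossom. In the graph with the top nodes contracted, the search grows an $M$-alternating forest whose \emph{roots} are the exposed terminals. Each node is \emph{outer}, \emph{inner} or \emph{unlabelled}, and every blossom is outer. For an outer top node $X$ other than a root, $\iota(X)$ denotes the inner node matched to it. Every edge $xy$ has non-negative \emph{slack}
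\[
w(xy)-\pi(x)-\pi(y)+\sum_{B\ni x,y}z_B,
\]
and is \emph{tight} if its slack is zero. The edges of $M$, of the forest and of the blossoms are tight.

A \emph{step} is taken along a tight edge from an outer node $x$ to a node $y$ in another top node. If $y$ is unlabelled, a \emph{grow step} makes $y$ inner and its mate outer. If $y$ is outer and in the same tree, a \emph{shrink step} forms a blossom from the resulting odd cycle of top nodes. If $y$ is outer and in another tree, the search \emph{stops} with an augmenting path. When no step is available, the time $\tau$, initially zero, advances. Outer potentials then rise at rate $1$, inner potentials fall at rate $1$, and $z_B$ rises at rate $2$ for maximal $B$. By induction, outer potentials are congruent to $\tau$ and inner ones to $-\tau$ modulo $1$, and $2\tau$ is an integer at every step.

For $y\in B$, the cycles of $B$ and its sub-blossoms determine a perfect matching $M(B,y)$ of $B-y$. Computing it from the outside in is called \emph{expanding $B$ with $y$ exposed}. Since its edges are tight,
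\begin{equation}\label{eq:expand}
w(M(B,y))+\pi(y)\quad\text{does not depend on }y\in B.
\end{equation}

\subsection{Building the graph during the search}

We run the search on $K$ under five rules. The actions in Rules 2--5 are \emph{forced}: they are carried out at once, recursively, before Rule 1 is applied again. A \emph{state} is a moment at which no forced action is pending. The rules give some vertices $v$ a colour $c(v)$ and a blossom $B_v$. We then write $p_v=p_v^{c(v)}$ and $q_v=q_v^{c(v)}$.

\begin{enumerate}[label=\textbf{Rule \arabic*.},leftmargin=*]
\item Prefer steps along internal edges, then steps along direct or terminal links, and last steps along reverse links.

\item Suppose a grow step is about to make inner the end $p_v^a$ of a plain link $p_u^bp_v^a$. First let $u$ own the edge $uv$, with $c(u)=a$. In $M$, replace the plain link and $u^2q_u^b$ by the direct link $u^2p_v^a$ and the port edge $p_u^bq_u^b$.

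\item Suppose a grow step labels a hub of $v$, and neither hub was labelled before.
\begin{enumerate}[label=(\roman*)]
\item If $v$ is not on $P$, the step starts at some $q_v^x$. Shrink the triangle $q_v^x,v^1,v^2$ into $B_v$ and put $c(v)=x$.
\item If $v$ is on $P$ and the hub, say $v^2$, becomes outer, grow along $v^2v^1$. Shrink the triangle $v^2,v^1,q_v^a$ into $B_v$ and put $c(v)=a$. Then grow along $q_v^ap_v^a$, unless $p_v^a$ is labelled.
\item If $v$ is on $P$ and the hub becomes inner with parent $y$, grow from $y$ to the other hub too. Then grow along $q_v^ap_v^a$ and $q_v^bp_v^b$, in each case unless the $p$-node is labelled.
\end{enumerate}

\item Suppose a shrink step absorbs a hub of a vertex $v$ of type (iii) for the first time. If the new blossom contains both hubs, then their parent is some $q_v^x$. Call the blossom $B_v$ and put $c(v)=x$. If it contains only one hub, say $v^1$, shrink along $v^1q_v^b$, call the result $B_v$, and put $c(v)=b$.

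\item When $B_v$ exists and $\pi(v^1)=0$, the vertex $v$ becomes \emph{active}. It takes ownership of all its unowned edges outside $E(P)$. New ports are unlabelled, have potential zero, and have their port edges in $M$.
\end{enumerate}

Rule 2 changes $M$ only at unlabelled nodes, and $M$ still represents $P$ at cost zero. It makes $u^2$ outer, so Rule 3(ii) applies to $u$ and may trigger Rule 2 at the next edge to the left. Thus the forced actions sweep along the path until they meet a labelled node or the terminal.

Consequently, in every state, the non-terminals with unlabelled hubs on a path of $P$ form a subpath, its \emph{middle}. The edges of the middle are the unowned edges of the path. Every non-terminal to the left of the middle has colour $a$, owns the edge on its right, and has a triangle as its blossom $B_v$. The middle disappears when one of its vertices falls under Rule 3(iii), or falls under Rule 3(ii) without owning an edge of $P$. That vertex is the \emph{pivot} of the path, and the same description then holds to its left and right.

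A reverse link $p_uv^i$ is \emph{full} if some blossom contains $B_u$ and $p_u$ but not $v^i$. The smallest blossom containing $B_u$ and $p_u$ is denoted by $B'_u$.

\begin{lemma}\label{lem:inv}
The rules are well defined, $\pi(v^1)=\pi(v^2)$ for all $v$, and the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $B_v$ exists, it contains $v^1$, $v^2$ and $q_v$, and $M(B_v,v^i)$ matches $q_v$ to the other hub. Moreover, $p_v$ is labelled and $\pi(p_v)\le\pi(v^1)\le\pi(q_v)$.
\item If $v$ was not active before the current time, its hubs and $p$-nodes have potential at most zero. Hence all newly inserted links and all virtual links have non-negative slack, and virtual links of positive cost are not tight.
\item Suppose a tight reverse link $p_uv^i$ joins different top nodes and is not full. Then its cost is zero, the port edge $p_uq_u$ is tight, and $\pi(v^1)=\pi(u^1)$. No step is taken along such a link.
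\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the steps. The two hubs of a vertex are labelled at the same time and become outer at the same time, so their potentials agree.

Suppose that Rule 3 is triggered by a reverse link $p_uv^i$ of colour $x$. Since $\pi(p_u)\le\pi(u^1)$, the direct link $u^1p_v^x$ would be tight if $p_v^x$ were unlabelled, and Rule 1 would have preferred it. So $p_v^x$ is labelled. If its port edge were in $M$, then $q_v^x$ would be outer, because otherwise its parent would be a hub. Rule 1 would then have preferred $q_v^xv^i$. Hence $v$ is on $P$ and $x\in\{a,b\}$. This justifies Rule 3(i).

Next consider Rule 4. A $q$-node has only one neighbour besides the hubs, so it lies in no blossom before a hub does. If the new blossom contains both hubs, then $v^1$, the top node of their parent $y$, and $v^2$ are consecutive on its cycle. Suppose that $y$ reached the hubs by reverse links, of colour $a$ say. The cycle continues from $v^1$ through $q_v^a$ to the top node of $p_v^a$, which must be a child of $q_v^a$ or a descendant of $v^2$. Both are impossible, since $p_v^a$ was labelled before the hubs. So $y$ is a $q$-node. If the new blossom contains only $v^1$, then $\pi(v^1)=\pi(v^2)=-\pi(q_v^b)$. The edge $v^1q_v^b$ is therefore tight, and it closes a cycle formed by the new blossom, $v^2$ and $q_v^b$.

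(a) The statement about $M(B_v,v^i)$ is read off the cycle of $B_v$ in each case, and the rules have labelled $p_v$. When $B_v$ is formed, $\pi(q_v)=-\pi(v^1)\ge0$, and the port edge gives $\pi(p_v)\le-\pi(q_v)$. From then on the hubs and $q_v$ rise at the largest possible rate.

(b) A hub cannot pass potential zero upwards without activating $v$. A node $q_v^x$ becomes inner only by a step from a hub of potential zero or by a step that triggers Rule 3(ii). In both cases $v$ is active at that time. So under our hypothesis $\pi(q_v^x)\ge0$, and the port edge gives $\pi(p_v^x)\le0$ as long as $q_v^x$ is in no blossom. When $q_v^x$ first enters a blossom, the cycle contains a tight edge from it to a hub. Then $\pi(p_v^x)\le-\pi(q_v^x)=\pi(v^1)$, and $\pi(p_v^x)\le\pi(v^1)$ persists. Finally, neither end of an unowned or newly owned edge was active before the current time.

(c) We have $\pi(v^1)\le\pi(u^1)$, since this held when $u$ took the edge. As $p_u$ and $q_u$ are in different top nodes, $\pi(p_u)\le-\pi(q_u)\le-\pi(u^1)$. Hence $\pi(p_u)+\pi(v^i)\le0$, and tightness forces cost zero and equality throughout. A step along the link would require $p_u$ to be outer, and Rule 1 would then prefer the port edge.
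\end{proof}

\begin{lemma}\label{lem:dual}
In any state at time $\tau>0$, every packing $Q$ satisfies $w(Q)\ge2\tau(|Q|-|P|)$. If equality holds, then the matching $N$ of Lemma~\ref{lem:route} consists of tight edges, covers all terminals covered by $M$, and has exactly one edge leaving each blossom with $z_B>0$.
\end{lemma}

\begin{proof}
Summing slacks shows that any complete matching $N$ of $\widehat K$ satisfies
\begin{equation}\label{eq:dual}
w(N)\ge\sum_{x\text{ covered by }N}\pi(x)-\sum_Bz_B\frac{|B|-1}2 .
\end{equation}
Equality holds if and only if all edges of $N$ are tight and exactly one leaves each blossom with $z_B>0$. (Terminals have degree one and lie in no blossom.) The matching $M$ attains equality at cost zero. The roots have potential $\tau$. All other terminals have potential less than $\tau$, since no step is available at time zero. Subtracting the equality for $M$ from \eqref{eq:dual} proves the lemma.
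\end{proof}

\section{Our algorithm}\label{sec:algo}

The main routine is Algorithm~\ref{alg:main}. It rests on a subroutine \Phase{} with the following guarantee, which we prove in this section.

\begin{proposition}\label{prop:phase}
Given $P$, $w$ and an integer $\Lambda\ge1$, the subroutine \Phase{} either correctly reports that $\lambda(P,w)>\Lambda$, or returns the integer $\lambda=\lambda(P,w)\le\Lambda$, a packing $P'$ with $g=|P'|-|P|\ge1$, and a set $Z\subseteq V$ with the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item $w(P')=\lambda g$.
\item $Z$ contains the ends of all edges in $E(P)\sd E(P')$, and $|Z|\le2|E(P)\sd E(P')|+3\lambda g$.
\item If a packing $Q$ satisfies $w(Q)=\lambda(|Q|-|P|)$ and no edge of $E(Q)\setminus E(P')$ meets $Z$, then $|Q|-|P|\le4g$.
\end{enumerate}
\end{proposition}

Let $w_P$ be the cost function with value $1$ outside $E(P)$. A \emph{unit phase} is a call $\Phase(P,w_P,n)$, after which $P$ is replaced by $P'$. Every packing has fewer than $n$ edges, so a unit phase either enlarges $P$ or proves it maximum. Thus Proposition~\ref{prop:phase} implies that Algorithm~\ref{alg:main} is correct.

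\begin{algorithm}[tb]
\caption{The main routine.}\label{alg:main}
\begin{algorithmic}[1]
\State $P\gets\emptyset$
\State Run up to $\lceil\sqrt n\rceil$ unit phases, and return $P$ if one of them proves it maximum.\label{line:first}
\For{$\Lambda=1,2,4,\dots,2^{\lceil\log_2\sqrt n\rceil}$}
  \For{$j=1,\dots,21$}\Comment{Each iteration is an \emph{epoch}.}
    \State $w\gets w_P$
    \While{$\Phase(P,w,\Lambda)$ returns a triple $(\lambda,P',Z)$}
      \State $w(e)\gets0$ for $e\in E(P')$, and $w(e)\gets w(e)+|e\cap Z|$ for $e\notin E(P')$
      \State $P\gets P'$
    \EndWhile
  \EndFor
\EndFor
\State Run unit phases until one of them proves $P$ maximum, and return $P$.\label{line:last}
\end{algorithmic}
\end{algorithm}

\subsection{Halting the search}

\Phase{} first runs the search through time $\Lambda/2$. If the search does not stop, the time can be advanced to $(\Lambda+1)/2$, and Lemma~\ref{lem:dual} gives $\lambda(P,w)>\Lambda$.

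Otherwise let $\tau$ be the stopping time. We run the search again and halt it at time $\tau$, before any step or activation at that time. We then take every available grow step along a link into a port not used by $M$, and no other step. Call the resulting state $\Sigma$. All its maximal blossoms have $z_B>0$. Also, every tight edge of $\widehat K$ at an inner node leads to an outer node. Indeed, inner nodes have negative potential, except for the $p$-nodes just labelled, all of whose neighbours are outer.

\begin{lemma}\label{lem:lane}
In $\Sigma$, let $p_uv^i$ be a tight reverse link that joins different top nodes and is not full. Then $uv\in E(P)$; say that $c(u)=a$. The hubs of $u$ lie in an outer top node $Y$, the hubs of $v$ lie in an outer top node $X$, and one of the following holds.
\begin{enumerate}[label={\rm(\Alph*)}]
\item $X\ne Y$, $\iota(Y)=p_v^a$, $q_v^a\in X$, and the port edge $p_v^aq_v^a$ is tight.
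\item $X=Y$, or else $\iota(X)=q_v^a$ and $p_v^a\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inv}(c), the edge has cost zero and $\pi(v^1)=\pi(u^1)$. Let $\tau_0<\tau$ be the time at which $u$ took it by Rule 2. Then $p_v^a$ became inner at time $\tau_0$. The hubs of $v$ were labelled at time $\tau_0$, as was the mate $q_v^a$ of $v^1$, and the hubs have been outer ever since.

Suppose that $q_v^a$ was labelled inner. Its parent is then $p_v^a$, which was already in a blossom with its mate $u^2$. Either $q_v^a$ is still inner, or it has been shrunk together with its parent and its mate. So (B) holds.

Otherwise $q_v^a$ has been outer since time $\tau_0$ and lies in $X$. Its port edge is tight as long as $p_v^a$ is inner. If $p_v^a$ is still inner, then (A) holds or $X=Y$. If not, then $p_v^a\in Y$, and the port edge was a tight edge between outer nodes before time $\tau$. Hence $X=Y$.
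\end{proof}

We call the link a \emph{lane} in case (A) and \emph{redundant} in case (B).

The unlabelled hubs are arranged in \emph{chains}, which are alternating paths of tight edges that begin and end with edges of $M$. A vertex $v$ not on $P$ with unlabelled hubs gives the chain $v^1,v^2$. A middle with leftmost vertex $l$ and rightmost vertex $r$ gives the chain
\[
q_l^a,\ l^1,\ l^2,\ q_l^b,\ p_l^b,\ \dots,\ p_r^a,\ q_r^a,\ r^1,\ r^2,\ q_r^b .
\]
A \emph{left attachment} is a tight edge of $K$ from an outer node to the left end of an $M$-edge of a chain. Its \emph{position} is the index of that $M$-edge, counted from the left. \emph{Right attachments} are defined in the same way. A left and a right attachment of a chain form a \emph{valid pair} if the position of the first is at most that of the second. They then enclose a \emph{segment} of the chain.

A \emph{bridge} is a tight edge of $K$ between two outer top nodes, other than a redundant link. An \emph{ascent} is an alternating path of tight edges in the contracted graph that starts at a root, passes through inner and outer top nodes in turn, and ends at an outer one.

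\subsection{Restoring a packing}\label{sec:restore}

\begin{lemma}\label{lem:restore}
Consider $g$ disjoint augmenting paths in the contracted graph of $K$, of one of two kinds:
\begin{itemize}
\item the single path with which the search stops, in the state in which it stops; or
\item paths in $\Sigma$ without redundant links, each formed by two ascents joined by a bridge or by a valid pair and its segment, where no chain is used twice.
\end{itemize}
Then in $O(m)$ time we can find a packing $P'$ with $|P'|=|P|+g$ and $w(P')=2\tau g$. It contains the edge of every link of positive cost on these paths.
\end{lemma}

\begin{proof}
Flip $M$ along the paths and expand the blossoms in reverse order of formation. On top nodes outside the paths this reproduces $M$. The result is a complete matching that attains equality in \eqref{eq:dual}, so it has cost $2\tau g$. By Lemma~\ref{lem:inv}(c), each reverse link in it is full or a lane. However, its links might connect two terminals of the same colour, so we modify the expansion.

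Suppose that $B'_u$ is about to be expanded, and the edge leaving it is a reverse link $p_uv^i$ of colour $x$. We inspect the other hub of $v$. If it is matched to $q_v^x$, or by a reverse link of colour $x$ that has already been switched, we do nothing. Otherwise we \emph{switch} the link: we move its end from $p_u$ to $u^1$ and expand $B'_u$ with $u^1$ exposed. By \eqref{eq:expand} and Lemma~\ref{lem:inv}(a), a switch does not increase the final cost.

The inspection is possible at that moment. If $v^i$ was outer when the link was selected, by a step or for one of our paths, then the link leaves $B_v$, and the other hub will be matched to $q_v$. Otherwise all blossoms containing a hub of $v$ are younger than $B'_u$ and have been expanded. The outcome is not upset by a later switch of a reverse link owned by $v$. Such a link would be the only edge leaving $B'_v$, so $p_uv^i$ would lie inside $B'_v$, and $B'_v$ would have been expanded already.

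We now orient and colour the links of the final matching.
\begin{itemize}
\item Terminal, direct and switched links point away from their owner and have its colour.
\item Unswitched reverse links point towards their owner and have its colour.
\item Plain links to the right of a used segment point left and have colour $b$. All other plain links point right and have colour $a$.
\end{itemize}
A plain link points away from $v$ only if the gadget of $v$ is matched internally as in $M$. With this exception, a link at $p_v^y$ enters $v$ and has colour $y$. We claim that, at each vertex $v$ with two links, either both enter with different colours, or one enters and the other leaves with the same colour.

If a direct or switched link leaves $v$, then it leaves $B_v$ from a hub. By Lemma~\ref{lem:inv}(a), the other link is at $p_v$, and it enters with colour $c(v)$. If a full unswitched reverse link leaves $v$, the inspection found the other link entering with the same colour. If a lane of colour $a$ leaves $v$, then $q_v^a$ is matched inside $X$, hence to the other hub, and the other link enters with colour $a$. If a plain link leaves $v$, the other link enters at the port of the same colour. Finally, suppose that both links enter. Two links at $p$-nodes have different colours, and a link is never switched when the other one already enters with its colour. This proves the claim.

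The links form cycles and $|P|+g$ paths between terminals. No non-terminal has two leaving links. So each path has exactly one vertex at which both links enter, and the colours of its two terminals arrive there unchanged. They are therefore different. Discarding the cycles leaves a packing $P'$ with $w(P')\le2\tau g$. Lemma~\ref{lem:dual} gives equality, so no link of positive cost was discarded.
\end{proof}

Lemmas~\ref{lem:dual} and~\ref{lem:restore}, applied to the state in which the search stops, show that $\lambda(P,w)=2\tau$. This is an integer, and we denote it by $\lambda$.

\subsection{Finding the augmenting paths}\label{sec:find}

Define a digraph $D$ on the outer top nodes of $\Sigma$. It has an arc from $Y$ to $X\ne Y$ for each tight edge of $K$ joining $\iota(Y)$ to $X$, with two exceptions. We omit redundant links. At a pivot $v$ with inner hubs, we omit $q_v^av^2$ and $q_v^bv^1$, the reverse links of colour $a$ at $v^1$, and those of colour $b$ at $v^2$. A path in $D$ to a root is an ascent read backwards.

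The arcs leaving $Y$ are ordered as follows. If $\iota(Y)$ is a $p$-node, the port edge comes first, then the links of positive cost, and then those of cost zero. If $\iota(Y)$ is a hub, at most one link of cost zero remains there, and it comes first. Ties are broken arbitrarily.

\begin{lemma}\label{lem:acyclic}
The digraph $D$ is acyclic.
\end{lemma}

\begin{proof}
Flip $M$ along a cycle of $D$ and expand the blossoms. The resulting matching covers the same nodes as $M$ and attains equality in \eqref{eq:dual}, so its cost is zero. Its links are therefore one link of each edge of $P$.

On a path of $P$, the left terminal link occupies $p_v^a$ at the first non-terminal $v$. So the next edge is not represented by a reverse link owned by $v$. Unless $v$ is the pivot or the right end of the middle, that edge is represented by a direct or plain link, which occupies the port of colour $a$ at the next vertex. Continuing in this way from both ends, we see that the matching differs from $M$ only by exchanges of hubs. So the cycle consists of the two hubs of a vertex and their mates. It meets two outer top nodes only if the hubs are inner, and then its edges outside $M$ have been omitted.
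\end{proof}

We shall delete nodes from $D$. A node is \emph{live} if a path of undeleted nodes leads from it to a root.

\begin{lemma}\label{lem:pair}
We can maintain a partition of the live nodes of $D$ into classes, such that all undeleted paths from a class to the roots pass through one common node, under the following operation.

$\Pair(X,X')$ returns two disjoint undeleted paths from $X$ and $X'$ to roots, if they exist, and deletes their nodes. Afterwards,
\begin{equation}\tag{$*$}\label{eq:priority}
\text{if a returned path uses an arc, then no earlier arc with the same tail has a live head.}
\end{equation}
Otherwise it fails, and if $X$ and $X'$ are live, it merges classes so that they lie in the same one. Any $O(m)$ calls take $O(m\,\alpha(m))$ time in total.
\end{lemma}

\begin{proof}
Liveness is maintained by counting the arcs to live nodes, and classes by disjoint set union~\cite{tarjan}. Each class has a \emph{representative}. Its other members are not roots, and their arcs to live nodes stay in the class. We search on representatives only, replacing each live head by its representative and ignoring the other heads. The call fails at once if $X$ or $X'$ is not live or if they share a class.

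Fix heights that decrease along arcs, are zero at the roots, and are otherwise distinct and positive. We grow two disjoint depth-first trees from the representatives of $X$ and $X'$, each with its own stack, scanning arcs in their order. The lowest visited node is the \emph{tip}. It is on top of its stack and has no scanned arc, and the other tree does the scanning. A newly reached node joins the scanning tree. If it is lower than the tip, it becomes the tip and the trees exchange roles. An arc to a visited node is skipped, but we remember it if it leads to the tip. We succeed as soon as two roots have been visited.

When a node becomes the tip, the previous tip is on top of the scanning stack, is live, and is lower than all the remaining visited nodes. (At the start, the higher starting node plays this role.) Hence, if the scanning stack runs empty before the tip changes, an arc to the tip has been remembered. We then move the tip to the scanning tree through this arc, and let the other tree scan. If its stack also runs empty before the tip changes, every visited node except the tip has been completely scanned. We merge all visited classes, with the tip as representative, and fail.

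On success, the two tree paths to the roots are disjoint. We extend them through their classes by following arbitrary arcs to live nodes. Every visited node off the two tree paths has been completely scanned. So no member of a visited class is live after the deletion, which gives \eqref{eq:priority}. A node whose arcs are scanned in a call is not a live representative afterwards, which gives the time bound.
\end{proof}

\Phase{} calls \Pair{} on the two top nodes of each bridge, and then processes the chains. We identify an attachment with its outer top node when we speak of liveness or call \Pair. For a chain, let $f_L$ be a leftmost live left attachment and $f_R$ a rightmost live right attachment. If they do not exist or do not form a valid pair, we skip the chain. Otherwise we try the valid pairs $(f_L,f)$, with $f$ moving from right to left, and then the valid pairs $(f,f_R)$, with $f$ moving from left to right. We stop at the first success. From then on the chain has the following properties.
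\begin{enumerate}[label=(C\arabic*)]
\item If there was no success, no valid pair has two disjoint undeleted paths to roots. Indeed, both members of a live valid pair have been merged into the class containing $f_L$ and $f_R$.
\item If there was a success, every live valid pair is attached within the used segment. Indeed, a left attachment further left, or a right attachment further right, either was not live or had been merged into the class of one of the successful attachments.
\end{enumerate}

Let $g$ be the number of successes. They give $g$ disjoint augmenting paths, which we call \emph{our paths}. Let $P'$ be the packing obtained from them by Lemma~\ref{lem:restore}, with $P'=P$ if $g=0$. The set $Z$ consists of
\begin{itemize}
\item the ends of the edges in $E(P)\sd E(P')$,
\item the pivots whose gadgets contain an end of an edge of our paths, and
\item the vertices whose gadgets meet a used segment.
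\end{itemize}

To bound $|Z|$, expand our paths without switches. They become augmenting paths in $K$ with at most $\lambda g$ links of positive cost. Starting from a root, they can reach the gadgets of a path of $P$ only by such a link. Hence $Z$ has at most $2\lambda g$ vertices of the second kind. A segment either lies in one gadget or meets only gadgets of ends of removed edges. So the third kind adds at most $g\le\lambda g$ vertices. This proves parts (a) and (b) of Proposition~\ref{prop:phase}.

\subsection{Bounding the remaining augmentations}

\begin{lemma}\label{lem:count}
Let $Q$ be a packing with $w(Q)=\lambda(|Q|-|P|)$ such that no edge of $E(Q)\setminus E(P')$ meets $Z$. Then $|Q|-|P|\le4g$.
\end{lemma}

\begin{proof}
Take the matching $N$ of Lemma~\ref{lem:route} in the state $\Sigma$. By Lemma~\ref{lem:dual}, $N\sd M$ contains $|Q|-|P|$ disjoint augmenting paths of tight edges in the contracted graph of $\widehat K$. We call them the \emph{$Q$-paths}. Tight edges at inner nodes lead to outer nodes. So each $Q$-path consists of two ascents, joined by an edge or by a stretch of unlabelled nodes.

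\medskip\noindent\emph{Step 1: normalizing the $Q$-paths.}
Suppose that a $Q$-path contains a redundant link $p_uv^i$. In the notation of Lemma~\ref{lem:lane}, either $X=Y$ or the path reaches $X$ directly from $Y$ through $q_v^a$. We shortcut it by the tight port edge $q_up_u$, which starts in $Y$. By Lemma~\ref{lem:route}(a) and (b), $N$ contains none of the edges omitted at inner hubs. By Lemma~\ref{lem:inv}(b), no virtual link at an inner node is tight. So the ascents are now paths of $D$, read backwards.

An unlabelled port not used by $M$ has no tight link, and a terminal has degree one. So a stretch of unlabelled nodes lies in one chain. Inside a chain, each edge of $N\setminus M$ joins the right end of an $M$-edge to the left end of a later one. This includes virtual links, and Lemma~\ref{lem:route}(b) excludes the only internal edges for which it fails. Hence the stretch runs monotonically along the chain. A virtual link at the outer node $p_l^a$ next to a chain is tight only if $\pi(p_l^a)=0$. In that case the port edge $p_l^aq_l^a$ is tight, and we use this attachment instead; likewise at $p_r^b$. Now the two ascents of every $Q$-path end at a bridge or at a valid pair.

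\medskip\noindent\emph{Step 2: links at $Z$.}
Liveness refers to the end of the phase. We claim that
\begin{equation}\tag{$\dagger$}\label{eq:dagger}
\parbox{0.85\textwidth}{no link of positive cost on a $Q$-path joins a live top node to an inner or unlabelled node in the gadget of a vertex of $Z$.}
\end{equation}
Suppose that such a link of an edge $e$ starts in the live top node $X$. It is not virtual, and if it is a reverse link, it is full. So $X$ is the owner of $e$ or contains the hubs of the owner. Since $e$ meets $Z$, we have $e\in E(P')$. The matching built in Lemma~\ref{lem:restore} thus has a link of $e$. That link has an end in $X$ for the same reason, and it is not in $M$. So $X$ lies on one of our paths and has been deleted, a contradiction.

\medskip\noindent\emph{Step 3: an ascent of a $Q$-path that starts at an undeleted root has only live nodes.}
Otherwise, let $Y$ be its first outer top node that is not live. Let $X$ be the previous one, and $f$ the edge from $X$ to $\iota(Y)$. Since $X$ is live, $Y$ has been deleted, and one of our paths leaves $Y$ by an arc $f'$. By \eqref{eq:priority}, $f$ comes after $f'$. Let $v$ be the vertex whose gadget contains $\iota(Y)$.

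Suppose that $\iota(Y)$ is a $q$-node. Its mate is either its $p$-node or a hub, and both hubs lie in one top node. So all arcs leaving $Y$ have the same head. Then $X$ has been deleted, a contradiction.

Suppose that $\iota(Y)$ is a hub. Then $v$ is a pivot in $Z$, and $f$ is not the link of cost zero, which comes first. So $f$ is a link of positive cost, or it starts at the $q$-node of a port not used by $M$. In the latter case the ascent entered that port from a live node by a link of positive cost. Both cases contradict \eqref{eq:dagger}.

Suppose that $\iota(Y)$ is a $p$-node and $f$ has positive cost. Then $f'$ has positive cost or is the port edge. If $f'$ has positive cost, its edge lies in $E(P')\setminus E(P)$, so $v\in Z$. If $f'$ is the port edge, then $v$ lies on $P$ and has labelled hubs. Either $v$ is a pivot, or $B_v$ is a triangle that we expand with $q_v$ exposed, in which case $v$ is not on $P'$. Again $v\in Z$, and \eqref{eq:dagger} is contradicted.

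It remains that $\iota(Y)$ is a $p$-node and $f$ is a link of cost zero. The direct links of an edge of $P$ at $\iota(Y)$ lead to $Y$ itself. So $f$ is a lane of an edge $e$ owned by $v$, and $\iota(Y)=p_v$. Let $Y'$ be the top node containing the hubs of $v$. The port edge $p_vq_v$ is tight by Lemma~\ref{lem:inv}(c). Thus $Y'$ is either $Y$ or the head of the first arc of $Y$, and it is not live by \eqref{eq:priority}. On the other hand, Lemma~\ref{lem:lane}(A) gives an arc from $Y'$ to the live node $X$. Hence $Y'$ has been deleted, and our path matches $\iota(Y')$ to a node outside $Y'$. So our matching contains no direct link of $e$. It contains no reverse link of $e$ either, switched or not, because $X$ is undeleted. Therefore $e\in E(P)\setminus E(P')$. Then $e$ meets $Z$ and cannot belong to $Q$, a contradiction.

\medskip\noindent\emph{Step 4: counting.}
At most $2g$ of the $Q$-paths contain a deleted root. Each of the others has two disjoint live ascents. These cannot end at a bridge, since \Pair{} would have succeeded on it. By (C1) and (C2), they end at two attachments within a used segment, all of whose vertices lie in $Z$.

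By \eqref{eq:dagger}, neither attachment is a link of positive cost, and neither starts at the $q$-node of a port not used by $M$. The only other attachments of a chain are the port edges at $p_l^a$ and $p_r^b$, and the reverse links of the two edges of $P$ adjacent to the middle. They start in at most four top nodes, so they serve at most two disjoint $Q$-paths. At most $g$ chains were used. Hence there are at most $2g+2g$ of the $Q$-paths in total.
\end{proof}

This is Proposition~\ref{prop:phase}(c). If $g$ were zero, then $Z$ would be empty, and the packing obtained from the path with which the search stops would violate Lemma~\ref{lem:count}. So $g\ge1$, and Proposition~\ref{prop:phase} is proved.

\section{Complexity}

\begin{lemma}\label{lem:time}
For $\Lambda=O(n)$, the subroutine \Phase{} runs in $O(m\,\alpha(n))$ time.
\end{lemma}

\begin{proof}
The graph $K$ has size $O(m)$. A port is looked up by its vertex and colour in constant time, using a table with lazy initialization~\cite[Exercise~2.12]{ahu}. The potential of a node is determined by the times at which it was labelled and became outer. The slack of an edge between top nodes does not involve $z$.

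As in~\cite{gabow}, we keep a bucket of events for each half-integer time, here split according to Rule 1. An edge is scheduled when it is inserted and when one of its ends becomes outer, and it is checked again when its time comes. Activations are scheduled in the same way. Top nodes are maintained by disjoint set union. So the search takes $O(m\,\alpha(m))$ time. Section~\ref{sec:find} makes $O(m)$ calls of \Pair{}, and all remaining work is linear. Finally, $\alpha(m)=O(\alpha(n))$.
\end{proof}

We call $\delta=\nu-|P|$ the \emph{deficiency} of $P$.

\begin{lemma}\label{lem:phases}
An epoch with parameter $\Lambda$ that starts with deficiency $\delta$ has $O(\Lambda\log(2+\delta/\Lambda))$ phases.
\end{lemma}

\begin{proof}
Consider a phase that returns $(\lambda,P',Z)$, and let $w'$ be the updated cost function. It vanishes exactly on $E(P')$, by Proposition~\ref{prop:phase}(b). For a packing $Q$, put $\zeta(Q)=\sum_{e\in E(Q)\setminus E(P')}|e\cap Z|$. Then
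\begin{equation}\label{eq:monotone}
w'(Q)\ \ge\ w(Q)-w(P')+\zeta(Q)\ \ge\ \lambda(|Q|-|P'|)+\zeta(Q).
\end{equation}
So $\lambda$ never decreases during an epoch.

Let $\rho$ be the largest value of $|Q|-|P|$ over packings with $w(Q)=\lambda(|Q|-|P|)$. Define $\rho'$ in the same way from $P'$, $w'$ and the same $\lambda$. A packing $Q$ attaining $\rho'$ has equality throughout \eqref{eq:monotone}. Hence $w(Q)=\lambda(|Q|-|P|)$ and $\zeta(Q)=0$. Proposition~\ref{prop:phase}(c) now gives
\[
\rho'+g\le\min\{\rho,\,4g\},\qquad\text{so that}\qquad \rho'\le3g\quad\text{and}\quad\rho'\le\tfrac34\rho .
\]
The next phase has the same $\lambda$ only if $\rho'\ge1$. Thus, if the first phase with a given value $\lambda$ gains $g_\lambda$ paths, there are $O(\log(2+g_\lambda))$ phases with that value. Since $\lambda\in\{1,\dots,\Lambda\}$ and $\sum_\lambda g_\lambda\le\delta$, the claim follows from the concavity of the logarithm.
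\end{proof}

\begin{lemma}\label{lem:deficiency}
An epoch with parameter $\Lambda$ that starts with deficiency $\delta$ ends with deficiency
\[
\delta'\le\frac{14}{15}\,\delta+\frac{n}{3\Lambda}.
\]
\end{lemma}

\begin{proof}
Put $\gamma=\delta-\delta'$. A phase adds at most $w(P')\le\Lambda g$ edges to the packing. So the epoch makes at most $\Lambda\gamma$ additions of edges, and hence at most $n+\Lambda\gamma$ removals. By Proposition~\ref{prop:phase}(b), the sizes of its sets $Z$ add up to at most $2n+7\Lambda\gamma$.

A maximum packing $Q$ has fewer than $n$ edges, and at most two at each vertex. Its cost at the end of the epoch is therefore at most $n+2(2n+7\Lambda\gamma)$. At that point $\lambda(P,w)>\Lambda$, so
\[
\Lambda\delta'\le w(Q)\le5n+14\Lambda(\delta-\delta').\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:total}
Algorithm~\ref{alg:main} runs $O(\min\{\nu+1,\sqrt n\})$ phases.
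\end{proposition}

\begin{proof}
If $\nu<\lceil\sqrt n\rceil$, it returns in line~\ref{line:first} after at most $\nu+1$ phases. Otherwise it suffices to show a bound of $O(\sqrt n)$.

Since $(14/15)^{21}<1/4$, the $21$ epochs with parameter $\Lambda$ turn a deficiency $\delta$ into one of at most $\delta/4+5n/\Lambda$. By induction, the deficiency is at most $20n/\Lambda$ before these epochs and at most $10n/\Lambda$ after them. By Lemma~\ref{lem:phases}, all epochs together have
\[
O\Bigl(\sum_{\Lambda}\Lambda\log\bigl(2+n/\Lambda^2\bigr)\Bigr)=O(\sqrt n)
\]
phases, where $\Lambda$ runs over the powers of two below $2\sqrt n$. They leave a deficiency of at most $10\sqrt n$, so line~\ref{line:last} also takes $O(\sqrt n)$ phases.
\end{proof}

Propositions~\ref{prop:phase} and~\ref{prop:total}, together with Lemma~\ref{lem:time}, prove Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:group}]
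Give the new pendant edges the identity permutation. If a path between new terminals is non-returning, then so is one of its subpaths between consecutive original terminals. So the optimum is again unchanged.

Colours are now read locally at each vertex. A link of an edge $uv$ owned by $u$ has colour $c(u)$ at $u$ and colour $\sigma_{uv}(c(u))$ at $v$, and the direct links end at the port of the latter colour. At a vertex of $P$, the letters $a$ and $b$ stand for the two colours transported there from the ends of its path. They are different because the path is non-returning.

Every argument above compares colours at a single vertex, across a single edge, or along a single path. In the last two cases the colours are identified by transport, so all proofs apply unchanged. In particular, each path built in Lemma~\ref{lem:restore} has a vertex at which the transported colours of its terminals differ, and so it is non-returning. The proofs never use the absence of parallel edges, except in the estimate $\alpha(m)=O(\alpha(n))$. Keeping the ports in a balanced search tree gives $O(m\log m)$ time per phase.
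\end{proof}

\end{document}
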